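\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,esint,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bS}{\mathbb S}
\newcommand{\bD}{\mathbb D}
\newcommand{\be}{\mathbf e}
\newcommand{\bn}{\mathbf n}
\newcommand{\bv}{\mathbf v}
\newcommand{\bx}{\mathbf x}
\newcommand{\bF}{\mathbf F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tO}{\widetilde O}

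\begin{document}
\title{Permanent Tidal Capture in Viscous Two-Body Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two equal self-gravitating incompressible liquid bodies with free boundaries and no surface tension, which start as round balls far apart and with positive orbital energy. For every positive viscosity and every sufficiently distant encounter, we prove that the Navier--Stokes--Poisson equations have a global regular solution, and we determine its final state. Above an explicit critical speed of approach the bodies escape. Below it they are captured for all time, their eccentricity follows Hut's equation, and they converge to a rigidly rotating circular binary. The main difficulty is that short surface waves are barely damped, while the tides accumulate a very large strain before the orbit becomes circular.
\end{abstract}
\maketitle

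\section{Introduction}

Two point masses that arrive from infinity with positive energy move on a hyperbola and separate forever. Fluid bodies need not do so. Each raises a tide on the other, the energy of the tide is drawn from the orbit, and the pair may be left bound. This is \emph{tidal capture}, proposed in \cite{FPR,PT} as a way of forming binary stars. Classical tidal theory \cite{Da,Al,Hu} predicts that friction then makes the orbit circular and locks the spins to it.

Miao and Shahshahani \cite{MS}, building on a linear analysis by Christodoulou, posed this problem for two inviscid liquid balls. They proved that a distant encounter is regular up to the first closest approach, and that the orbital energy can be negative there. They left open whether the orbit stays bounded afterwards. In this work we give the liquid an arbitrary positive viscosity, change nothing else in their model, and determine the motion for all time.

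We choose units in which the initial radius of each body, and its mass times the gravitational constant, equal one. With $\bD\bv$ the symmetric gradient and $\nu>0$, the equations for the bodies $\cB_1(t),\cB_2(t)$ are
\begin{equation}\label{NS}
\begin{cases}
\bv_t+\bv\cdot\nabla\bv-\nu\Delta\bv+\nabla\mathfrak p=-\nabla(\psi_{\cB_1}+\psi_{\cB_2}),\quad \dv\bv=0&\text{in }\cB_j(t),\\
(2\nu\bD\bv-\mathfrak p)\bn=0,\quad \partial\cB_j\text{ moves with velocity }\bv&\text{on }\partial\cB_j(t),
\end{cases}
\end{equation}
where $\psi_{\cB}(\bx)=-\frac3{4\pi}\int_{\cB}|\bx-\bx'|^{-1}d\bx'$. At $t=0$ the bodies are unit balls centered at $\pm\bx_1(0)$ and translating with velocities $\pm\bx_1'(0)$. These vectors are orthogonal to $\be=(0,0,1)$. The symmetries $\bx\mapsto-\bx$ and $x_3\mapsto-x_3$ persist in time, so the separation of the centers of mass has the form
\[X=2\bx_1=r(\cos\theta,\sin\theta,0).\]
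Let $L=r^2\theta'$. We define the speed at infinity $v_0$, the impact parameter $b$ and the small parameter $\eta$ by
\[4v_0^2=|X'(0)|^2-\frac4{r(0)},\qquad L(0)=L_0=4bv_0>0,\qquad \eta=\frac2{L_0^2}=\frac1{8b^2v_0^2}.\]
When $v_0^2\ll\eta$, point masses would come within a distance of about $1/(2\eta)$. The tide then has height of order $\eta^3$.

Let $I$ be the moment of inertia and $I\omega$ the angular momentum of $\cB_1$, per unit mass, about the axis through $\bx_1$ parallel to $\be$. Let $\vartheta'=\omega$, and let $\mathcal R_\vartheta$ be the rotation by $\vartheta$ about $\be$. The shape $D(t)$ and the relative velocity $w$ are defined by
\[\cB_1=\bx_1+\mathcal R_\vartheta D,\qquad \bv(\bx_1+\mathcal R_\vartheta z)=\bx_1'+\mathcal R_\vartheta\big(\omega\,\be\times z+w(z)\big).\]
Finally, let
\begin{equation}\label{const}
\tau=\frac{19\nu}2,\qquad \eps=9\sqrt2\,\tau\eta^{13/2},\qquad v_c^2=\frac{3861\pi}{32}\,\eps\eta,
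\end{equation}
and recall Hut's polynomials \cite{Hu} in the squared eccentricity:
\[f_1=1+\tfrac{31}2E+\tfrac{255}8E^2+\tfrac{185}{16}E^3+\tfrac{25}{64}E^4,\quad f_2=1+\tfrac{15}2E+\tfrac{45}8E^2+\tfrac5{16}E^3,\quad f_5=1+3E+\tfrac38E^2 .\]

\begin{theorem}\label{main}
For every $\nu>0$ there are $\eta_0,C>0$ with the following property. Suppose that
\[\eta\le\eta_0,\qquad 0<v_0^2\le\eta,\qquad r(0)\ge\eta^{-4},\qquad r'(0)<0.\]
\begin{enumerate}
\item \emph{(Global regularity.)} The system \eqref{NS} has a unique strong solution for all $t\geq0$. The surface $\partial D(t)$ is smooth and stays within $C\eta^3$ of the unit sphere in $C^{10}$.
\item \emph{(Final states.)} Either the bodies \emph{escape}, meaning $r\to\infty$, or they are \emph{captured} in the following sense. The separation converges to $r_\infty=\eta^{-1}(1+O(\eta^2))$, the angle $\theta-\vartheta$ converges, $\theta'$ and $\omega$ have a common limit, $\|w\|_{H^1}\to0$, and $D(t)$ converges in $C^{10}$. The limit is a rigidly rotating solution of \eqref{NS}.
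\item \emph{(Sharp threshold.)} If $v_0^2\le v_c^2-C\eta^8$, the bodies are captured, and $r\le 8/(v_c^2-v_0^2)$ at all times after the first closest approach. If $v_0^2\ge v_c^2+C\eta^8$, they escape, and $r'$ has a positive limit.
\item \emph{(Circularization.)} If the bodies are captured, their osculating eccentricity $e(t)$ satisfies, for all $t\ge0$,
\[\big|e(t)^2-\bar E\big(\eps(\theta(t)-\theta(0))\big)\big|\le C\eta^{1/2},\qquad\text{where}\quad \bar E'=-2\big(f_1-f_2^2/f_5\big)(\bar E),\quad \bar E(0)=1.\]
\end{enumerate}
\end{theorem}

The constants do not depend on $r(0)$, so the bodies can be started at infinity.

\begin{corollary}\label{entire}
For $\eta\le\eta_0$ and $0<v_0^2\le\eta$, there is a solution of \eqref{NS} on the whole time axis with the following behavior. As $t\to-\infty$ we have $r\to\infty$, $|\bx_1'|\to v_0$, $L\to L_0$, $\omega\to0$ and $\|w\|_{H^1}\to0$, and $D$ tends to the unit ball. The bound in (1) and the statements (2)--(4) hold, with $\theta(-\infty)$ in place of $\theta(0)$.
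\end{corollary}

\begin{remark}
Negative orbital energy at closest approach does not decide the outcome. By \eqref{mu}, \eqref{U} and \eqref{Kdot} below, during the first passage the orbital energy of \cite{MS} equals $\frac12v_0^2-\frac34r^{-6}+O(\eta^{15/2})$. For $\eta^{15/2}\ll v_0^2\ll\eta^6$ it is negative at closest approach, and yet the bodies escape.
\end{remark}

\begin{remark}
The viscosity may be arbitrarily small, but $\eta_0$ depends on it. We make no claim about permanent capture when $\nu=0$.
\end{remark}

The time lag $\tau$ comes from Darwin's linear theory of a viscous sphere \cite{Da}. The equation in (4) was derived formally, from a postulated constant time lag, in \cite{Al,Hu}. Rigidly rotating liquid binaries go back to Lichtenstein \cite{Li}. The closest rigorous work on dissipative tides known to us is that of Bambusi and Haus on a viscoelastic body attracted by a point mass. They proved local stability of the synchronous orbit \cite{BH}. They also proved a trichotomy between escape, collision and locking, assuming global existence, precompactness and a nondegeneracy condition \cite{HB}. For viscous liquids without surface tension, Solonnikov \cite{So} proved the stability of a single uniformly rotating self-gravitating body, and Guo and Tice \cite{GT} proved decay in a periodic layer. Those theorems concern small perturbations of one equilibrium. Here the solution travels from a hyperbolic orbit to a circular one, and its regularity has to be proved along the way.

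\subsection{Discussion of the Proof}

\subsubsection{A-priori estimates}
Without surface tension, a surface wave of degree $\ell$ relaxes only at a rate of order $1/\ell$. The tide strains the liquid at a rate $\delta\sim\eta^{9/2}$, and circularization takes a time of order at least $\eta^{-8}$. The accumulated strain $\int\delta\,dt$ is of order $\eta^{-7/2}$, so Gronwall's inequality allows Sobolev norms to grow by the factor $\exp(C\eta^{-7/2})$.

We absorb this growth with the weight $\exp\min(\ell,K(t))$. Degrees below $K$ are damped by gravity, and degrees above $K$ are controlled by letting $K$ decrease. This requires $K(0)\gg\eta^{-7/2}$. The price is a commutator of size $|V|K$, where $V$ is the velocity of the liquid along the surface relative to our parametrization. This commutator must be smaller than the damping $1/K$. For a radial graph $|V|\sim\eta^{9/2}$, which is too large. We therefore let the parametrization slide with the linear tidal flow, including its first Coriolis correction. This gives $|V|\lesssim\eta^{15/2}$ and opens the window $\eta^{-7/2}\ll K\ll\eta^{-15/4}$.

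Time-dependent exponential weights are a classical tool \cite{FT}. The sliding parametrization is in the spirit of the Lagrangian mean of \cite{AM}, and the pairing of low-order decay with a high-order bound is as in \cite{GT}.

\subsubsection{The orbit}
Because the window is narrow, we need an almost sharp bound on $\int\delta\,dt$ over infinite time. We therefore derive the equations of the orbit with errors that vanish at the final equilibrium, which is not known in advance. A Lyapunov function then gives $\int\delta\,dt\lesssim\eta^{-7/2}$ and closes the argument.

\subsection{Organization of the Paper}
Section~\ref{sec2} transfers the problem to a fixed ball. Section~\ref{sec3} proves regularity under assumptions on the orbit. Section~\ref{sec4} verifies those assumptions and proves the theorem. The appendices contain the Stokes estimate and the weighted product estimates. Throughout, implicit constants depend only on $\nu$, and $\eta$ is small. We write $\jb a=1+|a|$, and $B$ is the unit ball with boundary $\bS$.

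\section{The Equations in Moving Coordinates}\label{sec2}

\subsection{Local Existence}\label{loc}
We use the following theorem of Shibata \cite[Theorem 2.4]{Sh}. Consider a bounded domain of class $W^{7/4}_4$ and a solenoidal initial velocity in $B^{6/5}_{4,5/2}$. The free boundary problem without external force then has a unique solution, on a time interval depending only on the domain and on the norm of the data. Its Lagrangian velocity lies in $L^{5/2}_tW^2_4\cap W^{1,5/2}_tL^4$, and its pressure lies in $L^{5/2}_tW^1_4$.

The proof is a contraction in Lagrangian coordinates. The gravitational force has a weakly singular kernel, so it is a smooth $L^\infty$-valued function of the Lagrangian position in $W^2_4\subset C^1$. The same contraction therefore applies to \eqref{NS}; compare \cite{MZ}. These are our strong solutions. We need two standard by-products of the construction.

First, the existence time is uniform for well separated bodies that are $C^3$-close to balls and have $|\omega|+\|w\|_{H^2}\le1$. Here we use $H^2\subset B^{6/5}_{4,5/2}$.

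Second, the solution depends smoothly on $X(0)$ and $X'(0)$. Rotating these parameters rotates the solution. Hence all angular derivatives of the Lagrangian velocity, taken about the center of the initial ball, belong to the same class as the velocity. In particular $\partial D(t)$ is a $C^1$ family of smooth surfaces.

\subsection{The Frame of the Body}
Let $\varphi=\theta-\vartheta$, $\hat Y=(\cos\varphi,\sin\varphi,0)$ and $Y=r\hat Y$. The potential of $\cB_2$ in the frame of $\cB_1$ is $\Psi(z)=-\fint_D|Y+z+z'|^{-1}dz'$. Set
\[W=\Psi(z)-\Psi(0)-z\cdot\fint_D\nabla\Psi-\tfrac12\omega^2|\be\times z|^2,\qquad \tilde\Phi=\psi_D+W-c(t),\qquad \tilde q=\mathfrak p+\tilde\Phi .\]
Then \eqref{NS} becomes
\begin{equation}\label{rot}
\begin{gathered}
w_t+w\cdot\nabla w-\nu\Delta w+\nabla\tilde q=-2\omega\,\be\times w-\omega'\be\times z,\qquad \dv w=0\quad\text{in }D,\\
(\tilde q-2\nu\bD w)\bn=\tilde\Phi\bn\quad\text{on }\partial D.
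\end{gathered}
\end{equation}
A body exerts no net force or torque on itself. This and the choice of frame give
\begin{equation}\label{constr}
|D|=|B|,\qquad \int_Dz=\int_Dw=\int_Dz\times w=\int_{\partial D}\tilde\Phi\bn=0 .
\end{equation}
With $\cU(Y)=\fint_D\Psi$, they also give
\begin{equation}\label{Newton}
X''=-2\mathcal R_\vartheta\nabla_Y\cU,\qquad (I\omega)'=-\frac1{|B|}\int_{\partial D}\tilde\Phi\,\be\cdot(z\times\bn),\qquad \frac L4+I\omega=\frac{L_0}4 .
\end{equation}
When $D=B$ and $\omega=0$, the mean value property shows that $W$ equals
\[W^\sharp=-\frac1{|Y+z|}+\frac1r-\frac{Y\cdot z}{r^3}=Q+O(r^{-4}),\qquad Q=-r^{-3}|z|^2P_2\Big(\hat Y\cdot\frac z{|z|}\Big),\]
where $P_2$ is the Legendre polynomial.

\subsection{The Equations on a Fixed Ball}
The rotation group acts on tensor fields on $B$, $\bS$ and $\mathbb R^3$. We write $f_\ell$ for the isotypic component of degree $\ell$, and $\Lambda f=\sum\jb\ell f_\ell$. For scalars this is the expansion in spherical harmonics. The subscript $\top$ denotes the tangential part, and $u_n=u\cdot y$ on $\bS$.

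Let $Z(t)$ be a small smooth tangent field on $\bS$ with $Z(0)=0$, to be chosen in Section~\ref{boot}. By the implicit function theorem we may write
\[\partial D=\{y+\zeta(y):y\in\bS\},\qquad \zeta=hy+Z .\]
Fix a cutoff $\mathsf c\in C_c^\infty(-\frac12,\frac12)$ with $\mathsf c(0)=1$, and put
\[\hat\zeta(y)=\sum_\ell\mathsf c\big(\jb\ell(|y|-1)\big)\zeta_\ell(y/|y|),\qquad\Theta=y+\hat\zeta .\]
This extension commutes with rotations and maps $H^{j-1/2}(\bS)$ to $H^j(\mathbb R^3)$. Let $u=w\circ\Theta$ and $q=\tilde q\circ\Theta$. Choose $c(t)$ so that $\tilde\Phi\circ\Theta$ has mean zero on $\bS$. We write $\tilde\Phi\circ\Theta|_{\bS}=\Phi^\circ+\Phi$, where $\Phi^\circ$ has degree one and $\Phi$ contains the degrees $\ell\ge2$.

The field $u-\zeta_t$ is tangent to $\partial D$. Hence there is a tangent field $V$ on $\bS$ with
\begin{equation}\label{V}
u-\zeta_t=V+\nabla_V\zeta,\qquad\text{and so}\qquad (1+h)V+(\nabla_VZ)_\top=u_\top-Z_t .
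\end{equation}
The second relation determines $V$ and contains no derivative of $h$.

Let $\Gamma(\zeta)=\psi_{\Theta(B)}\circ\Theta|_{\bS}$. Expanding the single layer potential in spherical harmonics gives
\[d\Gamma(0)u=\fg u_n,\qquad \fg_\ell=1-\frac3{2\ell+1}\in[\tfrac25,1)\quad\text{for }\ell\ge2 .\]
Let $\Pi$ be the projection of $L^2(B)$ onto rigid motions. Our model system for $U=(u,q,\Phi)$, with data $\bF=(F,G,H,N)$ and $g$, is
\begin{equation}\label{lin}
\begin{cases}
u_t-\nu\Delta u+\nabla q+\Pi u=F,\qquad \dv u=\dv G&\text{in }B,\\
2\nu(\bD u\,y)_\top=H_\top,\qquad q-2\nu\,y\cdot\bD u\,y=\Phi+N&\text{on }\bS,\\
\Phi_t=(\fg u_n+g)_{\ge2}&\text{on }\bS .
\end{cases}
\end{equation}
Here $H$ is a field on $B$ supported in $|y|\ge\frac12$. The fields $u$, $G$ and $H$ always vanish at $t=0$.

\begin{lemma}\label{eqs}
Let $\mathfrak l(u)=5\fint_B(\be\times y)\cdot(\be\times u)$ and $\cC u=-2\be\times u+\mathfrak l(u)\,\be\times y$. The solution satisfies \eqref{lin} with $F=\omega\cC u+F^\circ$ and $g=W^\sharp_t-\nabla_V\Phi+g^\circ$, where
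\begin{align*}
F^\circ&=(\Theta_t-u)\cdot\nabla^\Theta u+\nu(\Delta^\Theta-\Delta)u-(\nabla^\Theta-\nabla)q+\Pi u-\omega'\be\times\hat\zeta-(\omega'+\omega\mathfrak l(u))\,\be\times y,\\
G&=u-\operatorname{cof}(\nabla\Theta)^Tu,\qquad H=\mathfrak a(y,\nabla\hat\zeta)\nabla_\top u,\qquad N=\Phi^\circ+\mathfrak b(y,\nabla\hat\zeta)\nabla u,\\
g^\circ&=(W-W^\sharp)_t\circ\Theta+(W_t^\sharp\circ\Theta-W_t^\sharp)+u\cdot(\nabla W)\circ\Theta+(d\Gamma(\zeta)-d\Gamma(0))u-\nabla_V\Phi^\circ .
\end{align*}
Here $\nabla^\Theta$ is the transformed gradient. The coefficients $\mathfrak a,\mathfrak b$ are rotation equivariant and analytic, and they vanish when $\nabla\hat\zeta=0$.
\end{lemma}

\begin{proof}
The formulas for $F$, $G$ and $N$ follow by substitution in \eqref{rot}. On $\bS$, incompressibility and the vanishing of the tangential stress are three linear equations for $\nabla u$. When $\zeta=0$ they can be solved for the radial derivative of $u$ in terms of $\nabla_\top u$, so the same is true when $\nabla\hat\zeta$ is small. This gives $H$ on $\bS$, and we extend it by the same formula with $y/|y|$ in place of $y$. Finally, by \eqref{V}, the operator $\partial_t+\nabla_V$ on $\bS$ is the material derivative. The material derivative of $\psi_D$ is $d\Gamma(\zeta)u$, which gives $g$.
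\end{proof}

We write $\bF^\circ=(F^\circ,G,H,N)$. Note that $\cC$ is bounded on $L^2$ and changes the degree by at most one.

\section{Energy Estimates}\label{sec3}

\subsection{General Setup}
For a positive weight $\varpi(\ell)$ and a Hilbert space $\mathcal X$ of fields, let $\|f\|_{\mathcal X,\varpi}^2=\sum\varpi(\ell)^2\|f_\ell\|_{\mathcal X}^2$. On the sphere we use
\[|f|_\varpi^2=\sum_\ell\varpi(\ell)^2\jb\ell^3\|f_\ell\|^2_{L^2(\bS)},\]
with inner product $(\cdot,\cdot)_\varpi$. At each time we define
\begin{align*}
\|U\|_\varpi&=\|u\|_{H^2,\varpi}+\|u_t\|_{L^2,\varpi}+\|q\|_{H^1,\varpi}+|\Phi|_{\varpi/\Lambda},\qquad [U]_\varpi=\|u\|_{H^1,\varpi}+|\Phi|_{\varpi/\Lambda},\\
\|\bF\|_\varpi&=\|F\|_{L^2,\varpi}+\|\dv G\|_{H^1,\varpi}+\|G_t\|_{L^2,\varpi}+\|H\|_{H^1,\varpi}+\|H_t\|_{L^2,\varpi/\Lambda}+|N|_{\varpi/\Lambda}.
\end{align*}
Given a nonincreasing function $K(t)\ge1$, a numerical subscript $\kappa$ refers to the weight
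\[\varpi_\kappa=e^{\min(\ell,K(t))}\jb\ell^\kappa.\]

\begin{lemma}\label{linear}
There is $c_0\in(0,1)$ such that solutions of \eqref{lin} have the following properties.
\begin{enumerate}
\item If $\partial_t\varpi\le c_0\varpi$, then $\int_0^t\|U\|_\varpi^2\lesssim\int_0^t\big(\|\bF\|_\varpi^2+|\Phi|^2_{\varpi/\Lambda}\big)$.
\item There is a function $g^\flat$ with $\int_0^t|g^\flat|_\varpi^2\lesssim\int_0^t\|\bF\|_\varpi^2$ for every weight as in (1). There are also energies $\mathfrak e_\ell\ge\frac12\|\Phi_\ell\|^2$, $\ell\geq2$, with $\mathfrak e_\ell(0)=\|\Phi_\ell(0)\|^2$. With $\tilde g=g+g^\flat$ and all norms in $L^2(\bS)$, they satisfy
\begin{equation}\label{mode}
\mathfrak e_\ell'+\frac{4c_0}{\jb\ell}\mathfrak e_\ell\le2(\tilde g_\ell,\Phi_\ell)+C\jb\ell^{-4}\|\tilde g_\ell\|^2 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Lemma~\ref{stokes}, with $\Phi$ included in $N$. For (2), split $u=u^a+u^b$, where $u^a$ solves the Stokes problem with data $\bF$ alone and $u^b$ solves it with normal stress $\Phi$ alone. Put $g^\flat=\fg u^a_n$. Its bound follows from Lemma~\ref{stokes}.

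Fix $\ell\ge2$ and drop the subscript, so that $\Phi_t=\fg u_n^b+\tilde g$. Testing with $u^b$ and using Korn's inequality gives
\[\frac d{dt}\big(\fg\|u^b\|_{L^2}^2+\|\Phi\|^2\big)+c\|u^b\|_{H^1}^2\le2(\tilde g,\Phi).\]
Let $\Xi$ be $\jb\ell^{-2}$ times the gradient of the harmonic extension of $\Phi$. Then
\[\Xi_n=\ell\jb\ell^{-2}\Phi,\qquad \|\Xi\|_{H^1}\lesssim\jb\ell^{-1/2}\|\Phi\|,\qquad \int_Bu^b\cdot\Xi_t=\jb\ell^{-2}(u^b_n,\fg u^b_n+\tilde g).\]
Testing with $\Xi$ therefore gives
\[\frac d{dt}\int_Bu^b\cdot\Xi+\frac c{\jb\ell}\|\Phi\|^2\lesssim\|u^b\|_{H^1}^2+\jb\ell^{-4}\|\tilde g\|^2 .\]
Adding a small multiple of this inequality to the previous one proves \eqref{mode}.
\end{proof}

\begin{corollary}\label{decay}
Fix $t$ and $\kappa$. For $t'\le t$ let
\begin{equation}\label{wt}
\varpi(t',\ell)=\varpi_\kappa(t',\ell)\Big(1+\frac{c_0(t-t')}{5\jb\ell}\Big)^{-5}.
\end{equation}
Then
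\[[U(t)]_\kappa^2+\int_0^t\|U\|_\varpi^2\,dt'\lesssim|\Phi(0)|_\varpi^2+\int_0^t\big(\|\bF\|_\varpi^2+|g|_\varpi^2\big)dt' .\]
\end{corollary}

\begin{proof}
We have $\partial_{t'}\varpi\le c_0\varpi/\jb\ell$. Multiply \eqref{mode} by $\varpi^2\jb\ell^2$, apply Young's inequality, sum and integrate. This bounds $|\Phi(t)|^2_{\varpi/\Lambda}$ and $\int|\Phi|^2_{\varpi/\Lambda}$. Now use Lemma~\ref{linear}(1). The bound on $u(t)$ follows from the embedding $L^2_tH^2\cap H^1_tL^2\subset C_tH^1$ on $[t-1,t]$, with $u$ extended by zero to negative times.
\end{proof}

For later use, the weight \eqref{wt} satisfies
\begin{equation}\label{wt2}
\varpi(t',0)\approx\jb{t-t'}^{-5},\qquad \varpi(t',0)\varpi_\kappa\le\varpi\le\varpi(t',0)\varpi_{\kappa+5}.
\end{equation}

\subsection{Bootstrap Assumptions and the Error Terms}\label{boot}
In the rest of this section the solution exists on $[0,T]$, and $\delta$ is a positive Lipschitz function such that
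\begin{gather}
r\gtrsim\eta^{-1},\qquad |r'|\lesssim1,\qquad|\omega|\lesssim\eta^{3/2},\qquad |Y'|r^{-4}\lesssim\delta,\qquad r(0)^{-3}\lesssim\delta(0),\label{H1}\\
\delta\lesssim\eta^{9/2},\qquad\delta(t')\le\big(1+\tfrac{c_0}4|t-t'|\big)^4\delta(t),\qquad\int_0^T\delta\,dt\le\eta^{-18/5}.\label{H2}
\end{gather}
We set
\[\gamma=\eta^{-1/20}\delta,\qquad K(t)=\eta^{-37/10}-\int_0^t\gamma .\]
Then $K\approx\eta^{-37/10}$, $\gamma K\le1$ and $|\gamma'|\le c_0\gamma$.

Let $U^0$ solve \eqref{lin} with zero initial data and the single source $g=W^\sharp$. Let $U^1$ solve it with zero initial data and the single source $F=\omega\cC u^0$. These solutions exist degree by degree, because for fixed $\ell$ the coupling to $\Phi$ is a bounded perturbation of the Stokes problem. We choose
\[Z=(u^0+u^1)_\top|_{\bS}.\]
The derivative $U^0_t$ solves \eqref{lin} with $g=W^\sharp_t$ and $\Phi(0)=W^\sharp(0)$. It is the linear tide. The derivative $U^1_t$ solves \eqref{lin} with $F=\omega\cC u_t^0+\omega'\cC u^0$ and zero initial data.

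\begin{proposition}\label{apriori}
Under \eqref{H1} and \eqref{H2}, the following estimates hold on $[0,T]$:
\begin{gather*}
[U]_{14}^2+\int_{(t-1)_+}^t\|U\|_{14}^2\lesssim\delta^2,\qquad|\zeta|_{13}\lesssim r^{-3}+\omega^2+\delta,\qquad|\zeta_t|_6\lesssim\delta,\\
|\omega'|+[U-U_t^0]_6\lesssim\eta^{3/2}\delta .
\end{gather*}
\end{proposition}

Call $\varpi=e^{\min(\ell,K)}\beta(\ell)$ \emph{admissible} if $\beta/\jb\ell^6$ is nondecreasing and $\beta/\jb\ell^{21}$ is nonincreasing. For such a weight we measure the amplitude and the rate of the tide by
\[A_\varpi=|\zeta|_\varpi+\varpi(0)\eta^3,\qquad M_\varpi=\|U\|_\varpi+\varpi(0)\delta,\qquad A=A_6,\qquad M=M_6 .\]
Here $\varpi(0)$ is the value at $\ell=0$. Note that $\varpi(0)A\le A_\varpi$ and $\varpi(0)M\le M_\varpi$. We prove the proposition by improving the bootstrap assumptions
\begin{equation}\label{BS}
A_{20}\le\eta^{1/4},\qquad[U]_6\le\delta/\eta,
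\end{equation}
which hold strictly at $t=0$.

All the norms involved are finite, and those in \eqref{BS} are continuous in time. Indeed, the exponential factor in the weights is bounded, and $\Theta$ and $\Phi$ are smooth in $y$ by Section~\ref{loc}. The angular derivatives of $(u,q)$ are controlled by applying Lemma~\ref{stokes} to rotational difference quotients of \eqref{lin}. The top-order coefficients there are small, and the other terms are of lower order.

We begin with some simple consequences of \eqref{BS}. Comparing \eqref{constr} and \eqref{Newton} with the same expressions for the ball gives
\begin{equation}\label{small}
|h_0|+|h_1|\lesssim|\zeta|_6^2,\qquad|\Pi u|+|\Phi^\circ|+|(I\omega)'|+|\omega'+\omega\mathfrak l(u)|\lesssim A[U]_6 .
\end{equation}
For the last term we used $I'=2\fint_D(\be\times z)\cdot(\be\times w)$ and $I=\frac25+O(A)$. In particular
\[|\omega'|\lesssim(A+|\omega|)[U]_6\lesssim\eta^{-3/4}\delta.\]

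We measure potentials by the supremum $\|\cdot\|$ over a fixed large complex ball. Apart from its centrifugal part, $W$ is an average over $D\times D$ of a function which is $O(r^{-3})$, and whose $Y$-derivative is $O(r^{-4})$. Therefore
\begin{equation}\label{W}
\|W\|\lesssim r^{-3}+\omega^2,\qquad\|W_t^\sharp\|\lesssim\delta,\qquad\|(W-W^\sharp)_t\|\lesssim A\big([U]_6+\delta\big).
\end{equation}
Now apply Corollary~\ref{decay}, with $K=\infty$, to $U^0$, $U^1$ and their time derivatives. Use \eqref{H2} and $r(t)\lesssim\jb{t-t'}r(t')$. For every fixed $\kappa$ we obtain
\begin{equation}\label{Z}
[U^0]_\kappa+[U^1]_\kappa\lesssim r^{-3},\qquad[U^0_t]_\kappa\lesssim\delta,\qquad[U^1_t]_\kappa\lesssim\eta^{3/2}\delta .
\end{equation}
Thus $|Z|_{\varpi\Lambda}\lesssim\varpi(0)r^{-3}$ and $|Z_t|_\varpi\lesssim\varpi(0)\delta$ for every admissible weight.

\begin{lemma}\label{nonlin}
Under \eqref{BS}, every admissible weight satisfies
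\begin{gather}
|V|_\varpi+|\zeta_t|_{\varpi/\Lambda}\lesssim M_\varpi+MA_\varpi,\qquad\|\bF^\circ\|_\varpi+|g^\circ|_\varpi\lesssim AM_\varpi+MA_\varpi,\label{N1}\\
|\Phi|_\varpi\lesssim A_\varpi,\qquad|\zeta|_\varpi\lesssim|\Phi|_\varpi+\varpi(0)(r^{-3}+\omega^2).\label{N2}
\end{gather}
\end{lemma}

\begin{proof}
We use the product rules of Appendix~\ref{appB}. In each product one factor carries the weight $\varpi$ and the others carry $\varpi_4$. The first bound in \eqref{N1} follows from \eqref{V} and \eqref{Z}. In the same way,
\begin{equation}\label{lowrate}
|V|_5+|\zeta_t|_4+\|u\|_{H^1,6}\lesssim[U]_6+\delta\lesssim\eta^3\le A .
\end{equation}

The differential terms in $\bF^\circ$ are of two kinds, each multiplied by analytic functions of $\nabla\hat\zeta$. The first kind contains a factor $\nabla\hat\zeta$ or $\nabla^2\hat\zeta$:
\begin{itemize}
\item $\nabla\hat\zeta\,(\nabla^2u,\nabla q,u_t)$ and $\nabla^2\hat\zeta\,\nabla u$, to be estimated in $L^2$;
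\item $\nabla\hat\zeta\,\nabla u$, to be estimated in $H^1$ (by Piola's identity $\dv G$ has this form);
\item $\nabla\hat\zeta\,\nabla_\top u_t$, to be estimated in $L^2$ with the weight $\varpi/\Lambda$.
\end{itemize}
Since $\|\hat\zeta\|_{H^2,\varpi}\lesssim|\zeta|_\varpi$, all of these are bounded by $AM_\varpi+MA_\varpi$.

The second kind consists of $\hat\zeta_t\nabla u$, $u\nabla u$ and $u\nabla\hat\zeta_t$ in $L^2$, and of $\nabla\hat\zeta_t\nabla_\top u$ in $L^2$ with the weight $\varpi/\Lambda$. Here $\|\hat\zeta_t\|_{H^1,\varpi}\lesssim|\zeta_t|_{\varpi/\Lambda}$. At least one of the two factors carries the low weight and is controlled by \eqref{lowrate}. These terms are therefore bounded by $A(M_\varpi+MA_\varpi)$. The remaining terms of $\bF^\circ$ are covered by \eqref{small}.

For $g^\circ$, expand the potentials in their Taylor series and use \eqref{W}. Use Lemma~\ref{grav} for $d\Gamma$, and \eqref{small} for $\Phi^\circ$. Finally,
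\begin{equation}\label{Phi}
\Phi=(\Gamma(\zeta)+W\circ\Theta)_{\ge2}=(\fg h+W)_{\ge2}+\big(\Gamma(\zeta)-\Gamma(0)-\fg h+W\circ\Theta-W\big)_{\ge2}.
\end{equation}
The last term has norm $O(A|\zeta|_\varpi)$. Together with \eqref{small} and \eqref{Z}, this gives \eqref{N2}.
\end{proof}

\subsection{Closing the Energy Estimates}
\begin{proof}[Proof of Proposition~\ref{apriori}]
\emph{Step 1. Decay at intermediate order.} Let $\varpi$ be the weight \eqref{wt}, with $\kappa=6$ or $\kappa=14$. Both $\varpi$ and $\varpi\Lambda$ are admissible. We treat transport as a source:
\[|\nabla_V\Phi|_\varpi\lesssim|V|_\varpi|\Phi|_5+|V|_4|\Phi|_{\varpi\Lambda}\lesssim AM_\varpi+MA_{\varpi\Lambda}.\]
By \eqref{wt2}, $MA_{\varpi\Lambda}\le\varpi(0)MA_{\kappa+6}\le A_{\kappa+6}M_\varpi$. Hence
\begin{equation}\label{src}
\|\bF^\circ\|_\varpi+|g^\circ-\nabla_V\Phi|_\varpi\lesssim A_{\kappa+6}M_\varpi .
\end{equation}
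Take $\kappa=14$ in Corollary~\ref{decay}. By \eqref{BS}, the terms proportional to $\|U\|_\varpi$, including $\omega\cC u$, are absorbed on the left. Since $\Phi(0)=W^\sharp(0)$, we obtain
\begin{equation}\label{mid}
[U(t)]_{14}^2+\int_0^tM_\varpi^2\,dt'\lesssim\jb t^{-10}\delta(0)^2+\int_0^t\jb{t-t'}^{-10}\delta(t')^2dt'\lesssim\delta(t)^2 .
\end{equation}
This improves the second assumption in \eqref{BS}. By \eqref{N2}, \eqref{V} and \eqref{small}, it gives the stated bounds on $\zeta$, $\zeta_t$ and $\omega'$. In particular $A_{13}\lesssim\eta^3$.

\emph{Step 2. The sliding velocity.} The difference $\tilde U=U-U_t^0-U_t^1$ has zero initial data. It solves \eqref{lin} with the data $\bF^\circ$ and $g^\circ-\nabla_V\Phi$, and with the additional force
\[\omega\cC\tilde u+\omega\cC u^1_t-\omega'\cC u^0 .\]
Apply Corollary~\ref{decay} with $\kappa=6$. The term $\omega\cC\tilde u$ is absorbed. All other sources are $O(\eta^3\delta(t))$ in the weighted norm, by \eqref{Z}, \eqref{src}, \eqref{mid} and $A_{12}\lesssim\eta^3$. So $[\tilde U]_6\lesssim\eta^3\delta$, which gives the stated bound on $U-U^0_t$. Since $u_\top-Z_t=\tilde u_\top$, equation \eqref{V} yields
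\begin{equation}\label{Vsmall}
|V|_4\lesssim\eta^3\delta,\qquad K^2|V|_4\lesssim\eta^{15/2-37/5}=\eta^{1/10}.
\end{equation}

\emph{Step 3. The top order.} Define
\[m=\jb\ell^{-1}+\gamma,\qquad\varpi_*=m^{-1/2}\varpi_{20},\qquad\cN=|\Phi|_{20}^2,\qquad\cD=|\Phi|^2_{m^{1/2}\varpi_{20}}.\]
The weight $\varpi_*$ is admissible, and $\partial_t\varpi_*\le c_0\varpi_*$. We also have
\[\gamma\cN\le\cD,\qquad|\Phi|^2_{\varpi_*/\Lambda}\le\cD,\qquad M\le M_{20}\lesssim M_*,\qquad A_*^2\lesssim\gamma^{-1}(\cN+\eta^6).\]

Multiply \eqref{mode} by $\varpi_{20}^2\jb\ell^3$. For $\ell<K$ we have $\jb\ell^{-1}\gtrsim m$, because $\gamma K\le1$. For $\ell>K$ the decrease of $K$ supplies the additional damping $2\gamma$. Summing over $\ell$ and using Young's inequality, we get
\[\frac d{dt}\sum_\ell\varpi_{20}^2\jb\ell^3\mathfrak e_\ell+c\cD\lesssim|g^\flat|_*^2+|g^\circ|_*^2+\delta^2+|(\nabla_V\Phi,\Phi)_{20}|+|\nabla_V\Phi|_{18}^2 .\]
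We have $|V|_{20}\lesssim M_{20}$, $|\Phi|_5\lesssim\delta$ and $K|\Phi_{\le4K}|_{20}^2\lesssim K^2\cD$. So Lemma~\ref{comm} and \eqref{Vsmall} give
\begin{equation}\label{trans}
|(\nabla_V\Phi,\Phi)_{20}|+|\nabla_V\Phi|_{18}^2\lesssim\eta^{1/10}\cD+\delta\cN+\delta M_{20}^2\lesssim\eta^{1/20}\cD+\delta M_*^2 .
\end{equation}
By \eqref{N1} and Step 1,
\[\|\bF\|_*^2+|g^\circ|_*^2\lesssim\eta^3M_*^2+\gamma^{-1}M^2(\cN+\eta^6).\]
Integrate in time, apply Lemma~\ref{linear} with the weight $\varpi_*$, and absorb the small terms. This gives
\begin{equation}\label{top}
\cN(t)+\int_0^t(\cD+M_*^2)\lesssim\cN(0)+\int_0^t\delta^2+\int_0^t\gamma^{-1}M^2(\cN+\eta^6).
\end{equation}

It remains to bound the last integral. On each interval of length one, \eqref{mid} and \eqref{H2} give $\int\gamma^{-1}M^2\lesssim\eta^{1/20}\delta$. The equation for $\Phi$ and \eqref{trans} give $\cN'\lesssim\cN+M_{20}^2$, and therefore
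\[\cN(t)\lesssim\int_{(t-1)_+}^t(\cN+M_{20}^2)+\cN(0)\mathbf 1_{t\le1}.\]
By Fubini's theorem, the last integral in \eqref{top} is at most a constant times
\[\cN(0)+\eta^{1/20}\int_0^t\delta\,(\cN+M_*^2+\eta^6).\]
The terms with $\cN$ and $M_*$ are absorbed, since $\delta\cN\le\eta^{1/20}\cD$. Using $\int\delta^2\lesssim\eta^{9/2-18/5}$, we conclude that $\cN\lesssim\eta^{9/10}$. By \eqref{N2}, $A_{20}\lesssim\eta^{9/20}$. This improves the first assumption in \eqref{BS} and completes the proof.
\end{proof}

\section{Tidal Friction}\label{sec4}

\subsection{The Equations of the Orbit}
Let $\fn=\sqrt2\,\eta^{3/2}$, and introduce the variables
\[\rho=\frac1{\eta r},\quad p=-\frac{r'}{\sqrt{2\eta}},\quad\lambda=\frac L{L_0},\quad\Omega=\frac\omega\fn,\quad\sigma=\frac{\varphi'}\fn=\lambda\rho^2-\Omega,\quad a=\frac{r^2r''}2 .\]
We use the time $s=\int_0^t\fn\rho^2dt'$, and denote $d/ds$ by a dot. Then
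\[\dot\theta=\lambda,\qquad\dot\rho=p,\qquad\dot p=-a,\qquad a=\lambda^2\rho-r^2\partial_r\cU .\]
The quantity $d=|p|+|a|+|\sigma|$ vanishes exactly on synchronous circular motions. For a solution on $[0,T]$ define
\[\delta(t)=\eta^{9/2}\max_{0\le t'\le T}\frac{\rho(t')^2d(t')}{(1+\frac{c_0}4|t-t'|)^4},\qquad d^*(s)=\max_{0\le s'\le s(T)}\frac{d(s')}{\jb{s-s'}^2}.\]
Our assumptions on the orbit are
\begin{equation}\label{OB}
\rho\le4,\qquad|\Omega|\le20,\qquad d\le100,\qquad\int_0^T\delta\,dt\le\eta^{-18/5}.
\end{equation}
They hold strictly for small $T$.

We have $|Y'|/r\lesssim\fn d$, $\rho(0)\le\eta^3$ and $d(0)\ge\frac12$. So \eqref{OB} implies \eqref{H1} and \eqref{H2}, and Proposition~\ref{apriori} applies. In particular $\lambda=1+O(\eta^2)$, by \eqref{Newton}. Since $\rho(t')\lesssim\jb{t-t'}\rho(t)$ and $|s-s'|\lesssim|t-t'|$, we also have
\begin{equation}\label{dstar}
\eta^{9/2}\rho^2d\le\delta\lesssim\eta^{9/2}\rho^2d^* .
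\end{equation}

\begin{lemma}\label{lag}
Under \eqref{OB}, the components of degrees two and three satisfy $\Phi_2=\tau Q_t+O(\eta\delta)$ and $\|u_3\|_{H^1}\lesssim\eta\delta$.
\end{lemma}

\begin{proof}
By Proposition~\ref{apriori} it suffices to prove this for $U_t^0$. In degree three the data are smaller than $\delta$ by a factor $\eta$, so Corollary~\ref{decay} gives the second claim.

For degree two, consider
\[u^s=\tfrac14(5|y|^2-8)\nabla Q_t-Q_t\,y,\qquad q^s=\tfrac{21}2\nu Q_t,\qquad\Phi^s=\tfrac{19}2\nu Q_t .\]
Since $Q_t$ is a harmonic quadratic polynomial, $\dv u^s=0$ and $\nu\Delta u^s=\nabla q^s$. On $\bS$ we have $2\bD u^sy=Q_t\,y$ and $\fg_2u^s_n=-Q_t$. Thus $U^s$ solves \eqref{lin} with $g=Q_t$ once the time derivatives of the unknowns are deleted.

Apply Corollary~\ref{decay} to $(U_t^0)_2-\min(t,1)U^s$. Its initial value is $Q(0)=O(\eta\delta(0))$, and its sources are of size $\|Q_{tt}\|+\mathbf 1_{t\le1}\|Q_t\|$. For $t\le1$ we have $\rho\lesssim\eta^3$, so $\|Q_t\|\lesssim\rho\delta\lesssim\eta\delta$. Next, $|r''|/r\lesssim\eta^3d$, and
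\[\varphi''=L'r^{-2}-2\theta'r'/r-\omega'=O(\eta^3d+\eta^{3/2}\delta).\]
Hence $\|Q_{tt}\|\lesssim r^{-3}(\eta^3d+\eta^{3/2}\delta)\lesssim\eta\delta$, and the first claim follows.
\end{proof}

\begin{proposition}\label{orbit}
Let $j=5(1-\lambda)/(8\eta^2)$. Under \eqref{OB},
\begin{align}
a&=\lambda^2\rho-1-\eta^5(9\rho^5+3\Omega^2\rho^2)-\mathfrak f+3\eps\rho^6p+O(\eta\eps d^*),\label{O1}\\
\dot\lambda&=-\eps\rho^4\sigma+O(\eta\eps d^*),\label{O2}\\
\Omega&=j\big/\big(1+\tfrac54\eta^3\rho^3+\mathfrak i\big)+O(\eta^4d^*).\label{O3}
\end{align}
Here $|\mathfrak f|\lesssim\eta^7$, $|\dot{\mathfrak f}|\lesssim\eta^7d^*$, $|\mathfrak i|\lesssim\eta^3$, $|\dot{\mathfrak i}|\lesssim\eta^6d^*$ and $|\dot\Omega|\lesssim\eta^3d^*$.
\end{proposition}

\begin{proof}
We say that a $C^1$ function of $t$ is $\tO(\eta^k)$ if it is $O(\eta^k)$ and its derivative is $O(\eta^{k-3}\delta)$. By \eqref{dstar}, its $s$-derivative is then $O(\eta^kd^*)$. Exponents add under multiplication. Both $\zeta$ and $W$ are $\tO(\eta^3)$, and a smooth function of $Y$ that is homogeneous of degree $-k\le-2$ is $\tO(\eta^k)$. The noncentrifugal part of $W-W^\sharp$ is $\tO(\eta^6)$. So \eqref{Phi} gives
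\begin{equation}\label{h2}
h_2=\tfrac52\big(\Phi_2-Q-\tfrac13\omega^2P_2(y\cdot\be)\big)+\tO(\eta^6),\qquad\|h-h_2\|_{H^1}\lesssim\eta^4 .
\end{equation}

For a unit vector $\xi$ let $\mu(\xi)=\fint_D|z|^2P_2(\xi\cdot z/|z|)\,dz$. Then $\mu(\xi)=3\fint_{\bS}h_2P_2(\xi\cdot y)+\tO(\eta^6)$. By Lemma~\ref{lag} and the identity $\fint_{\bS}P_2(\xi\cdot y)P_2(\xi'\cdot y)=\frac15P_2(\xi\cdot\xi')$,
\begin{equation}\label{mu}
\mu(\xi)=\tfrac32(1-\tau\partial_t)\big(r^{-3}P_2(\xi\cdot\hat Y)\big)-\tfrac12\omega^2P_2(\xi\cdot\be)+\tO(\eta^6)+O(\eta\delta).
\end{equation}

\emph{The radial force.} The multipole expansion of the interaction potential is
\begin{equation}\label{U}
\cU=-r^{-1}-2r^{-3}\mu(\hat Y)+\sum_{k\ge3}\cU_k .
\end{equation}
Here $r^{k+1}\cU_k$ is the average over $D\times D$ of a harmonic polynomial of degree $k$ in $z+z'$. For $k=3$ only the harmonic cubic moments of $D$ enter. They are $O(\eta^4)$ by \eqref{h2}, and their derivatives are $O(\eta\delta)$ by Lemma~\ref{lag}. For $k\ge4$ the averages vanish when $D=B$, so they are $\tO(\eta^3)$ with constants $C^k$. Hence $r^2\partial_r\sum\cU_k=\tO(\eta^7)$, and
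\[r^2\partial_r\cU=1+9r^{-5}+27\tau r'r^{-6}+\tfrac32\omega^2r^{-2}+\tO(\eta^7)+O(\eta^3\delta).\]
Since $r'/r=-\fn\rho p$ and $\eps=9\tau\fn\eta^5$, this is \eqref{O1}.

\emph{The torque.} Let $\partial_\alpha$ be the azimuthal derivative on $\bS$. To first order in $\zeta$, $\be\cdot(z\times\bn)=-\partial_\alpha h$. Therefore \eqref{Newton}, \eqref{small}, \eqref{h2} and Lemma~\ref{lag} give
\[(I\omega)'=3\fint_{\bS}\Phi\,\partial_\alpha h+O(\eta^6\delta)=-\tfrac{15}2\tau\fint_{\bS}Q_t\,\partial_\alpha Q+O(\eta^4\delta).\]
Now $Q_t=-3(r'/r)Q-\varphi'\partial_\alpha Q$ and $\fint_{\bS}(\partial_\alpha Q)^2=\frac35r^{-6}$. So $(I\omega)'=\frac92\tau r^{-6}\varphi'+O(\eta^4\delta)$. Since $L'=-4(I\omega)'$, we obtain \eqref{O2}.

\emph{The spin.} Conservation of angular momentum reads $\Omega=2j/(5I)$. By the volume constraint, $\fint_D|z|^2=\frac35+\tO(\eta^6)$. Hence
\[I=\tfrac23\fint_D|z|^2-\tfrac23\mu(\be)=\tfrac25+\tfrac12r^{-3}+\tfrac13\omega^2+\tO(\eta^6)+O(\delta).\]
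This gives \eqref{O3}, with $\mathfrak i=\frac56\omega^2+\tO(\eta^6)$. The bounds on $\dot\Omega$ and $\dot{\mathfrak i}$ follow from $|\omega'|\lesssim\eta^{3/2}\delta$.
\end{proof}

\subsection{The Accumulated Strain}
Consider the potential
\[\mathcal V(\rho,s)=\tfrac12\lambda^2\rho^2-(1+\mathfrak f)\rho-\eta^5\big(\tfrac32\rho^6+\Omega^2\rho^3\big).\]
For $0\le\rho\le4$ we have $\mathcal V_{\rho\rho}=1+O(\eta^2)$. Its minimum point satisfies $\rho_*=1+O(\eta^2)$ and $|\dot\rho_*|\lesssim\eps d^*$. Define
\[x=\rho-\rho_*,\qquad\chi=\lambda\rho_*^2-\frac j{1+\frac54\eta^3\rho_*^3+\mathfrak i},\qquad\cE=\tfrac12p^2+\mathcal V(\rho)-\mathcal V(\rho_*)+\tfrac45\eta^2\chi^2 .\]
By Proposition~\ref{orbit},
\begin{equation}\label{rel}
a=\mathcal V_\rho+O(\eps d^*),\qquad\sigma=\lambda(\rho^2-\rho_*^2)+\chi+O(\eta^3d^*),\qquad\tfrac85\eta^2\dot\chi=\dot\lambda+O(\eta^8d^*).
\end{equation}
In particular $|x|+|\chi|\lesssim d^*$.

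When $\cE$ is differentiated, the contributions of $\dot{\mathfrak f}$ and $\dot\Omega$ carry a factor $x$, and that of $\dot\rho_*$ vanishes. Thus
\begin{equation}\label{Edot}
\begin{split}
\dot\cE&=-3\eps\rho^6p^2+\dot\lambda\big(\lambda(\rho^2-\rho_*^2)+\chi\big)+O(\eta^7d^{*2})\\
&=-\eps(3\rho^6p^2+\rho^4\sigma^2)+O(\eta^7d^{*2}).
\end{split}
\end{equation}
It is essential that the error is quadratic in $d^*$.

\begin{proposition}\label{global}
The solution is global, \eqref{OB} holds for every $T$, and uniformly in $T$
\begin{equation}\label{L1}
\int d^*ds\lesssim\eps^{-1},\qquad\int\delta\,dt\lesssim\eta^{-7/2}.
\end{equation}
\end{proposition}

\begin{proof}
Assume \eqref{OB}. Divide $[0,s(T)]$ into the intervals $J_n=[2\pi n,2\pi(n+1)]\cap[0,s(T)]$, $0\le n\le n_*$. Let $d_n=\max_{J_n}d$ and $d_n^*=\max_k\jb{n-k}^{-2}d_k$, so that $d^*\approx d_n^*$ on $J_n$. Let $\cE_n,\chi_n,j_n$ and $e_n$ be the values of $\cE,\chi,j$ and $\sqrt{x^2+p^2}$ at $s=2\pi n$.

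By \eqref{rel}, the quantities $\dot x-p$, $\dot p+x$ and $\dot\chi$ are $O(\eta^2d^*)$. So on $J_n\cup J_{n+1}$, for some phase $\alpha_n$ and up to errors $O(\eta^2d_n^*)$,
\begin{equation}\label{osc}
x=e_n\cos(s+\alpha_n),\qquad p=-e_n\sin(s+\alpha_n),\qquad\chi=\chi_n,\qquad\sigma=2x+x^2+\chi_n .
\end{equation}
It follows that, for $n<n_*$,
\begin{equation}\label{rec}
d_n+d_{n+1}\lesssim e_n+|\chi_n|+\eta^2d_n^*,\qquad\cE_{n+1}-\cE_n=-\eps\mathcal G(e_n,\chi_n)+O(\eta^7d_n^{*2}),
\end{equation}
where
\[\mathcal G(e,\chi)=\int_0^{2\pi}\Big[3(1+e\cos s)^6e^2\sin^2s+(1+e\cos s)^4(2e\cos s+e^2\cos^2s+\chi)^2\Big]ds .\]
Restricting this integral to $\cos s\ge0$ shows that $\mathcal G\gtrsim e^2+\chi^2$ on bounded sets. Also
\[\cE_n=\big(\tfrac12+O(\eta^2)\big)e_n^2+\tfrac45\eta^2\chi_n^2.\]

Let $\mathsf w_n=(1+c_1\eps n)^2$, with $c_1>0$ small. Then $\mathsf w_n\le\jb{n-k}^2\mathsf w_k$, and therefore $\sum\mathsf w_nd_n^{*2}\lesssim\sum\mathsf w_nd_n^2$. Together with the first estimate in \eqref{rec}, this gives
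\[\sum_{n\le n_*}\mathsf w_nd_n^{*2}\lesssim1+\sum_{n<n_*}\mathsf w_n(e_n^2+\chi_n^2).\]
Multiply the second relation in \eqref{rec} by $\mathsf w_{n+1}$ and sum by parts. Since $\cE_n\geq0$ and $\mathsf w_{n+1}-\mathsf w_n\le3c_1\eps\mathsf w_n$, for small $c_1$ we get
\[\eps\sum_{n<n_*}\mathsf w_n(e_n^2+\chi_n^2)\lesssim1+\eta^7\sum_{n\le n_*}\mathsf w_nd_n^{*2}.\]
As $\eta^7\ll\eps$, it follows that $\sum\mathsf w_nd_n^{*2}\lesssim\eps^{-1}$. Since $\sum\mathsf w_n^{-1}\lesssim\eps^{-1}$, the Cauchy--Schwarz inequality gives the first bound in \eqref{L1}. By \eqref{dstar}, $\delta\,dt\lesssim\eta^3d^*ds$, which gives the second.

We now improve the other assumptions in \eqref{OB}. Let $k_0=v_0^2/\eta\le1$. Then $e_0^2=1+2k_0+O(\eta^2)$. By \eqref{rec}, $\cE_{n+1}\le(1-c\eps)\cE_n+C\eta^7$. Hence $e_n^2\le3+o(1)$, and so $\rho<3$ and $|p|<2$. From \eqref{O2}, \eqref{O3} and \eqref{osc},
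\begin{equation}\label{spin}
j_{n+1}-j_n=\tfrac{5\pi}4\eta^{-2}\eps\big(f_2(e_n^2)-f_5(e_n^2)j_n+O(\eta)\big).
\end{equation}
Here we used that $f_2(e^2)$ and $f_5(e^2)$ are the averages of $(1+e\cos s)^6$ and $(1+e\cos s)^4$. We have $f_5\ge1$, $0<f_2/f_5<9$ and $j_0=0$. It follows that $|j|<11$, $|\Omega|<12$ and $d<50$.

All of \eqref{OB} has been improved, so it holds as long as the solution exists. By Proposition~\ref{apriori}, the surface stays close to $\bS$. Moreover, every time interval whose length is half the uniform existence time of Section~\ref{loc} contains a time at which $|\omega|+\|w\|_{H^2}\le1$. Restarting from such times shows that the solution is global.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (1) follows from Propositions~\ref{apriori} and~\ref{global}. We now let $T\to\infty$ in the definitions of $\delta$ and $d^*$, and put $s_\infty=\lim_{t\to\infty}s(t)$.

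\emph{Proof of (2).} If $s_\infty<\infty$, then $\int\rho^2dt<\infty$. As $\rho$ is Lipschitz in $t$, it tends to zero, and the bodies escape.

Suppose that $s_\infty=\infty$. By \eqref{L1} and the slow variation of $d^*$ and $\delta$, both tend to zero. The functions $\lambda$, $\Omega$ and $\rho_*$ have integrable derivatives, and $x\to0$. So $\rho$ converges to a limit $1+O(\eta^2)$. Also $\sigma\to0$, and $\varphi$ converges because $\dot\varphi=\sigma/\rho^2$ is integrable.

By Proposition~\ref{apriori}, $u$ tends to zero in $H^1$, and $\Phi$ and $\Phi^\circ$ tend to zero. The derivative $\zeta_t$ is integrable in time, so by interpolation $\zeta$ converges in $C^{10}$. Finally $r',r'',L'\to0$, so $X''+\omega^2X\to0$. Hence, in the limit,
\[\psi_D+\Psi-\tfrac12\omega^2|\be\times(z+Y/2)|^2\]
is constant on $\partial D$. This is the condition for a rigid rotation to solve \eqref{NS}.

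\emph{Proof of (3).} Let
\[\cK=\tfrac12p^2+\tfrac12\lambda^2\rho^2-\rho-\eta^5\big(\tfrac32\rho^6+\Omega^2\rho^3\big)+\tfrac45\eta^2j^2 .\]
By Proposition~\ref{orbit},
\begin{equation}\label{Kdot}
\cK(0)=k_0+O(\eta^7),\qquad\dot\cK=-\eps(3\rho^6p^2+\rho^4\sigma^2)+O(\eta^7).
\end{equation}

For bounded $s$ we have $j=O(\eta^{9/2})$. Moreover $(\rho,p,\sigma)=(\bar\rho,\dot{\bar\rho},\bar\rho^2)+O(\eta^2)$, where
\[\bar\rho=1+\sqrt{1+2k_0}\,\cos(s-s_0),\qquad0<s_0<\pi,\qquad\bar\rho(0)=\rho(0).\]
The first closest approach occurs at $s_0+O(\eta^2)$. Let $s_1$ be the next zero of $p$, or $s_\infty$ if there is none. Then $s_1\le s_0+\pi+O(\eta^2)$, and there are two cases.
\begin{itemize}
\item If $s_1$ is a zero of $p$, then $0<\rho(s_1)\lesssim\eta^2$ and $\cK(s_1)\le C\eta^{11}$.
\item If $s_1=s_\infty$, then $\rho\to0$ and $\cK(s_1)=\frac12p(s_1)^2+\frac45\eta^2j^2\ge0$, where the last term is $O(\eta^{11})$.
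\end{itemize}
In both cases $[0,s_1]$ agrees with one arch of $\{\bar\rho>0\}$, up to a set on which $|\bar\rho|\lesssim\eta^2$. The integral of $3\bar\rho^6\dot{\bar\rho}^2+\bar\rho^8$ over that arch is a Lipschitz function of $k_0$. At $k_0=0$ it equals
\[\int_0^{2\pi}\big(6(1+\cos s)^7-2(1+\cos s)^8\big)ds=2\pi\Big(6\cdot\frac{429}{16}-2\cdot\frac{6435}{128}\Big)=\frac{3861\pi}{32}.\]
With $k_c=v_c^2/\eta$, we conclude that
\[\cK(s_1)=(1+O(\eps))k_0-k_c+O(\eta^7).\]

Let $C$ be large. If $k_0\ge k_c+C\eta^7$, then $\cK(s_1)\ge\eta^7$. So the second case occurs, and $p$ has a nonzero limit. The bodies escape with positive speed.

If $k_0\le k_c-C\eta^7$, then $\cK(s_1)\le-\frac12(k_c-k_0)$, and the first case occurs. By \eqref{Kdot}, $\cK$ increases by at most $O(\eta^7)$ on any $s$-interval of length at most $2\pi$. Since $\cK=\frac12(x^2+p^2-1)+O(\eta^2)$, the amplitude in \eqref{osc} is at least $\frac12$ whenever $\cK\ge-\frac14$. Over an interval of length $2\pi$ that starts at such a point, $\cK$ decreases, because $\eps\gg\eta^7$. Hence $\cK\le-\frac14(k_c-k_0)$ for all $s\ge s_1$.

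As $\cK\ge-2\rho$, this gives $r\le8/(v_c^2-v_0^2)$ for $s\geq s_1$. The same bound holds between the first closest approach and $s_1$, where $r$ is increasing. By (2), the bodies are captured.

\emph{Proof of (4).} By (3), capture implies $k_0\lesssim\eps$. The squared osculating eccentricity is
\[e^2=(\lambda^2\rho-1)^2+\lambda^2p^2=2\cE+O(\eta^2).\]
Let $E_n=2\cE_n$. Then $E_0=1+O(\eta^2)$, $E_n=e_n^2+O(\eta^2)$ and $E_{n+1}-E_n=O(\eps)$. So \eqref{spin} gives
\[|j_n-(f_2/f_5)(E_n)|\lesssim\eta+(1-c\eta^{-2}\eps)^n .\]
Evaluating the integral $\mathcal G$, we find
\[\mathcal G(e,1-j)=2\pi(f_1-2f_2j+f_5j^2)(e^2).\]
Put $\mathcal H=f_1-f_2^2/f_5$. Since $\chi_n=1-j_n+O(\eta^2)$, relation \eqref{rec} becomes
\[E_{n+1}-E_n=-4\pi\eps\Big(\mathcal H(E_n)+O\big(\eta^{1/2}+(1-c\eta^{-2}\eps)^n\big)\Big).\]
The transient term contributes $O(\eta^2)$ in total.

We have $\mathcal H(0)=0$ and $\mathcal H'(0)=\frac72$. Also $\mathcal H>0$ on $(0,1]$, because $2\pi\mathcal H$ is the minimum of $\mathcal G$ over $\chi$. Thus $\bar E$ enters, in bounded time, a neighborhood of zero where its equation is a contraction. The discrete Gronwall inequality before that time, and the contraction after it, give $|E_n-\bar E(2\pi\eps n)|\lesssim\eta^{1/2}$ for all $n$. Finally, $\theta-\theta(0)=(1+O(\eta^2))s$ and $\bar E$ decays exponentially. This proves (4). \qed

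\begin{proof}[Proof of Corollary~\ref{entire}]
Fix $\eta$ and $v_0$, and let $r(0)\to\infty$. Translate and rotate each solution so that the first closest approach occurs at $t=0$ with $\theta=0$, and normalize $\vartheta=0$ there. Proposition~\ref{apriori} bounds $(u,q,\zeta)$ uniformly on bounded time intervals. By the Aubin--Lions and Arzel\`a--Ascoli lemmas, a subsequence converges to a solution on $\mathbb R$. The orbital variables, and with them $\delta$ and $d^*$, converge locally uniformly. The estimates of this section therefore pass to the limit, and the proofs of (2)--(4) apply to it.

On the incoming leg, while $\rho\le\frac12$, we have $\dot p>0$ and hence $p\gtrsim\sqrt{k_0}$. The time $s$ elapsed since the start is therefore $O(\rho/\sqrt{k_0})$. It follows that
\[|\lambda-1|+|\Omega|+|\cK-\cK_{\rm initial}|\lesssim\rho/\sqrt{k_0},\]
and $\cK_{\rm initial}\to k_0$ as the initial separation tends to infinity. Together with $\delta\lesssim\rho^2$ and Proposition~\ref{apriori}, this gives the stated behavior as $t\to-\infty$.
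\end{proof}

\appendix
\section{The Stokes Problem}

\begin{lemma}\label{stokes}
Let $(u,q)$ solve the first two lines of \eqref{lin} with $\Phi=0$. If $c_0$ is small and $\partial_t\varpi\le c_0\varpi$, then
\[\int_0^t\big(\|u\|_{H^2,\varpi}^2+\|u_t\|_{L^2,\varpi}^2+\|q\|^2_{H^1,\varpi}\big)\lesssim\int_0^t\|\bF\|_\varpi^2 .\]
\end{lemma}

\begin{proof}
Fix the degree $\ell$. We remove $G$, $H$ and $N$ by corrections that are local in time, with constants independent of $\ell$.

Solve $\Delta\phi=\dv G$ with $\phi|_{\bS}=0$. Then $\|\nabla\phi\|_{H^2}\lesssim\|\dv G\|_{H^1}$ and $\|\nabla\phi_t\|_{L^2}\lesssim\|G_t\|_{L^2}$. Subtracting $\nabla\phi$ from $u$ removes $G$. The tangential stress of $\nabla\phi$ involves only $\nabla_\top\nabla\phi$. After a radial cutoff it can therefore be added to $H$, with the required norms.

Next, write $\varrho=|y|$ and $\hat y=y/\varrho$, and define
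\[\mathcal If(\varrho\hat y)=\int_\varrho^1e^{-\jb\ell(\varrho'-\varrho)}f(\varrho'\hat y)\,d\varrho' .\]
On $\varrho>\frac12$ we have $\|\mathcal If\|_{L^2}\lesssim\jb\ell^{-1}\|f\|_{L^2}$ and $\partial_\varrho\mathcal If=\jb\ell\mathcal If-f$. Let $u^H=\operatorname{curl}(\tilde{\mathsf c}\,\hat y\times\mathcal I^2H)$, where $\tilde{\mathsf c}(\varrho)$ is supported in $\varrho>\frac12$ and equals one near $\varrho=1$. Then
\[\|u^H\|_{H^2}\lesssim\|H\|_{H^1},\qquad\|u^H_t\|_{L^2}\lesssim\jb\ell^{-1}\|H_t\|_{L^2}.\]
On $\bS$ we have $u^H=0$ and $2\bD u^Hy=-H_\top$. Adding $u^H/\nu$ to $u$ removes $H$. Subtracting from $q$ the harmonic extension of the resulting normal stress removes $N$.

We are left with $u_t+\mathcal Au=\mathbb PF$ and $u(0)=0$. Here $\mathbb P$ is the projection onto solenoidal fields, and $\mathcal A$ is the self-adjoint operator of the form $2\nu\int|\bD u|^2+\|\Pi u\|^2$. By Korn's inequality $\mathcal A$ is positive definite. Testing with $\mathcal Au$ gives
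\[\frac d{dt}\|\mathcal A^{1/2}u\|^2+\|\mathcal Au\|^2\le\|F\|^2.\]
For small $c_0$ this inequality can be multiplied by $\varpi^2$ and integrated, and the derivative of the weight is absorbed. Elliptic regularity for the stationary traction problem \cite[Chapter IV]{BF} gives $\|u\|_{H^2}+\|q\|_{H^1}\lesssim\|\mathcal Au\|+\|F\|$. Summing over $\ell$ completes the proof.
\end{proof}

\section{Analytic Preparations}\label{appB}
In this appendix $\varpi=e^{\min(\ell,K)}\beta(\ell)$, where $\beta$ is nondecreasing and $\beta(2\ell)\lesssim\beta(\ell)$. All constants are independent of $K$.

\begin{lemma}\label{prod}
Let $\mathsf B$ be a rotation equivariant bilinear map between Hilbert spaces of fields. Suppose that
\[\|\mathsf B(f,g)\|\lesssim\|f\|_{\mathcal X}\|\Lambda^2g\|_{\mathcal Y'}\qquad\text{and}\qquad\|\mathsf B(f,g)\|\lesssim\|\Lambda^2f\|_{\mathcal X'}\|g\|_{\mathcal Y}.\]
Then
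\[\|\mathsf B(f,g)\|_\varpi\lesssim\|f\|_{\mathcal X,\varpi}\|g\|_{\mathcal Y',4}+\|f\|_{\mathcal X',4}\|g\|_{\mathcal Y,\varpi}.\]
\end{lemma}

\begin{proof}
Consider the terms $\mathsf B(f_k,g_i)$ with $i\le k$; the others are symmetric. By the Clebsch--Gordan rule, such a term has degrees in $[k-i,k+i]$. On this range $\varpi\lesssim\varpi(k)e^{\min(i,K)}$. For fixed $i$, each degree arises from at most $2i+1$ values of $k$. The sum is therefore bounded by
\[\|f\|_{\mathcal X,\varpi}\sum_i\jb i^{5/2}e^{\min(i,K)}\|g_i\|_{\mathcal Y'}\lesssim\|f\|_{\mathcal X,\varpi}\|g\|_{\mathcal Y',4}.\qedhere\]
\end{proof}

We apply the lemma to the following products.
\begin{itemize}
\item On $\bS$, $L^2\times L^2\to L^2$. This uses $\|f\|_{L^\infty}\lesssim\|\Lambda^2f\|_{L^2}$.
\item If one factor is supported in the shell $\frac12\le|y|\le\frac32$, then $H^1\times H^1\to H^1$ and $H^1\times L^2\to L^2$. This uses in addition that $H^1$ controls the $L^2$ norm on each sphere.
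\item On $B$, the product $u\nabla u'$ is bounded in $L^2$ by $\|u\|_{H^2}\|u'\|_{H^1}$ and also by $\|u\|_{H^1}\|u'\|_{H^2}$.
\end{itemize}
Iterating the lemma gives the corresponding bound for $k$ factors, with constant $C^k$. It therefore extends to analytic functions of arguments that are small in the $\varpi_4$ norm. Fixed vectors and polynomials are treated as additional factors.

\begin{lemma}\label{grav}
If $|\zeta|_4$ is small, then $\Gamma(\zeta)$ is a convergent series of multilinear terms $\Gamma_k$, and
\[|\Gamma_k(\zeta^1,\dots,\zeta^k)|_\varpi\le C^k\sum_i|\zeta^i|_\varpi\prod_{i'\ne i}|\zeta^{i'}|_4 .\]
\end{lemma}

\begin{proof}
Let $J=\det\nabla\Theta$ and $\mathsf M=J(\nabla\Theta)^{-1}(\nabla\Theta)^{-T}-\mathrm{Id}$. On $\mathbb R^3$, the function $\tilde\psi=\psi_{\Theta(B)}\circ\Theta$ satisfies
\[\nabla\tilde\psi=\nabla\Delta^{-1}(3J\mathbf 1_B)-\nabla\Delta^{-1}\dv(\mathsf M\nabla\tilde\psi).\]
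The operators $\nabla\Delta^{-1}:L^2(B)\to H^1(\mathbb R^3)$ and $\nabla\Delta^{-1}\dv:H^1\to H^1$ are bounded and commute with rotations. The matrix $\mathsf M$ is analytic in $\nabla\hat\zeta$ and is supported in the shell. Solve by a Neumann series in $H^1(\mathbb R^3)$, apply Lemma~\ref{prod} to each term, and take the trace on $\bS$.
\end{proof}

\begin{lemma}\label{comm}
For a tangent field $V$ and a scalar $\Phi$ on $\bS$,
\[|(\nabla_V\Phi,\Phi)_{20}|\lesssim|V|_4\big(|\Phi|_{20}^2+K|\Phi_{\le4K}|_{20}^2\big)+|V|_{20}|\Phi|_5|\Phi|_{20}.\]
\end{lemma}

\begin{proof}
Let $\mathsf m$ be the multiplier with symbol $\varpi_{20}(\ell)\jb\ell^{3/2}$. Integration by parts gives
\[(\nabla_V\Phi,\Phi)_{20}=\int_{\bS}\big([\mathsf m,\nabla_V]\Phi\big)\,\mathsf m\Phi-\frac12\int_{\bS}(\dv V)(\mathsf m\Phi)^2 .\]
The second integral is $O(|V|_4|\Phi|_{20}^2)$. In the first, decompose into pairs $(V_i,\Phi_k)$. The pairs with $i>k$ contribute $O(|V|_{20}|\Phi|_5|\Phi|_{20})$, as in Lemma~\ref{prod}.

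Let $i\le k$ and $|\ell-k|\le i$. The exponential factor of $\mathsf m$ takes the same value at $\ell$ and at $k$ unless $k\le K+i$. In that case either $k\le2K$ or $k\le2i$. Therefore
\[\jb k\,|\mathsf m(\ell)-\mathsf m(k)|\lesssim\jb i\,e^{\min(i,K)}\,\mathsf m(k)\big(1+K\mathbf 1_{k\le2K}\big).\]
When $k\le2K$, the output degree is at most $4K$. Summing as in Lemma~\ref{prod}, and using
\[\sum_i\jb i^{3/2}e^{\min(i,K)}\|V_i\|_{L^\infty}\lesssim|V|_4,\]
we obtain the first term in the estimate.
\end{proof}

\end{document}
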